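# Every irreducible boundary mechanism is a reservoir: ergodicity, Fick's law and Gaussian fluctuations for symmetric exclusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the one-dimensional symmetric exclusion process to an arbitrary irreducible Markov dynamics on a finite boundary window, running at the same speed as the bulk. We assume no reversibility, monotonicity, duality or smallness. We prove that the half-line process is ergodic, so the mechanism selects a unique density. We also prove that the boundary occupation time up to time $T$ fluctuates by at most $T^{1/2+\varepsilon}$, uniformly in the initial state. For a segment with two such mechanisms we deduce Fick's law, the hydrodynamic limit, and Gaussian fluctuations both along the evolution and in the non-equilibrium stationary state. In this generality even the law of large numbers was open.

## 1. Introduction

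### 1.1 Model and results

A *boundary mechanism* is an irreducible Markov generator $\mathcal B$ on $\mathsf S\times\{0,1\}$, where $\mathsf S$ is a finite set. The second coordinate is the occupation variable $\eta(0)$, and we call the pair the *window*. The half-line process on $\mathsf S\times\{0,1\}^{\{0,1,\dots\}}$ has generator
$$\mathcal L=\mathcal B+\sum_{x\ge0}\mathcal L_x,\qquad \mathcal L_xf(\eta)=f(\eta^{x,x+1})-f(\eta),$$
where $\eta^{x,x+1}$ exchanges $\eta(x)$ and $\eta(x+1)$. We write $P_t$ for its semigroup.

Take $\mathsf S=\{0,1\}^{K-1}$ and include the exchanges inside the window in $\mathcal B$. This covers every rule for creating, destroying and moving particles on $K$ sites that is irreducible together with those exchanges. For example, the outermost site may flip at any positive rate depending on the whole window.

**Theorem 1.** Let $\mathcal B$ be any boundary mechanism.

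(a) There is a unique invariant measure $\mu$, and $P_tf\to\mu(f)$ uniformly for every continuous $f$. There is $\rho=\rho(\mathcal B)\in(0,1)$ with $\mu(\eta(x))=\rho$ for all $x\ge0$.

(b) Let $X_t=\int_0^t(\eta_u(0)-\rho)\,du$. For all $\varepsilon>0$ and $T\ge1$,
$$\sup_\eta\Big(E_\eta\sup_{t\le T}X_t^2\Big)^{1/2}\le C_\varepsilon T^{1/2+\varepsilon}.$$

Now consider the segment $\{0,\dots,N\}$, with mechanisms $\mathcal B_-$ at $0$ and $\mathcal B_+$ at $N$. Let $\mu_N$ be its invariant measure. Put $\rho_\pm=\rho(\mathcal B_\pm)$ and $\bar\rho(a)=\rho_-+(\rho_+-\rho_-)a$.

Given a measurable $\rho_0:[0,1]\to[0,1]$, let $\rho_t$ solve $\partial_t\rho=\partial_a^2\rho$ with boundary values $\rho_\pm$. Let $\rho^N_t$ solve the discrete equation $\partial_t\rho^N=N^2\Delta\rho^N$ with the same boundary values, from deterministic $[0,1]$-valued data converging weakly to $\rho_0$. With $e_k(a)=\sqrt2\sin(k\pi a)$, define
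$$\mathcal Y^N_t(k)=N^{-1/2}\sum_{x=1}^{N-1}e_k(x/N)\big(\eta_{tN^2}(x)-\rho^N_t(x)\big)\qquad(1\le k<N),$$
and $\mathcal Y_t^N(k)=0$ for $k\ge N$. Let $\mathcal H$ be the Hilbert space with squared norm $\sum_k k^{-4}y(k)^2$.

**Theorem 2.** For any two boundary mechanisms the following hold.

(a) *Fick's law.* For every $\varepsilon>0$, $\max_x|\mu_N(\eta(x))-\bar\rho(x/N)|\le C_\varepsilon N^{-1+\varepsilon}$. The stationary current is $(\rho_--\rho_+)/N+O(N^{-2+\varepsilon})$.

(b) *Hydrodynamic limit.* If the empirical density of $\eta_0$ converges weakly in probability to $\rho_0$, then that of $\eta_{tN^2}$ converges to $\rho_t$.

(c) *Non-equilibrium fluctuations.* If $\mathcal Y^N_0\Rightarrow\mathcal Y_0$ in $\mathcal H$, then $\mathcal Y^N\Rightarrow\mathcal Y$ in $D([0,T],\mathcal H)$, where
$$d\mathcal Y_t(k)=-\pi^2k^2\mathcal Y_t(k)\,dt+dW_k(t).$$
The $W_k$ are jointly Gaussian centered martingales, independent of $\mathcal Y_0$, with $\frac d{dt}\langle W_k,W_l\rangle_t=\int_0^12\rho_t(1-\rho_t)e_k'e_l'$.

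(d) *Stationary fluctuations.* Under $\mu_N$, with $\rho^N(x)=\bar\rho(x/N)$, the field $\mathcal Y_0^N$ converges in law in $\mathcal H$ to the centered Gaussian field with covariance
$$\bar\rho(a)(1-\bar\rho(a))\,\delta(a-b)-(\rho_+-\rho_-)^2(a\wedge b)(1-a\vee b).$$

Thus, up to the central limit scale, a mechanism acts only through the single number $\rho(\mathcal B)$.

### 1.2 Previous work

For ordinary one-site reservoirs these results are classical. See Spohn [S] and Landim–Milanés–Olla [LMO] for the fluctuations.

For non-reversible mechanisms that are not slowed down, Erignoux, Landim and Xu [ELX] proved the stationary law of large numbers in three cases:

- the boundary generator does not raise the degree of polynomials of degree one and two;
- the rates depend weakly on the configuration;
- the boundary is accelerated by a diverging factor.

Erignoux [E] proved the hydrodynamic limit in the first two cases. He stated as open the case of rates that depend strongly on the configuration. Theorem 2 settles that case for all irreducible mechanisms, and also gives the fluctuations.

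Other work slows the boundary down. De Masi, Presutti, Tsagkarogiannis and Vares [DPTV] introduced births and deaths in a window at rate of order $1/N$. Erignoux, Gonçalves and Nahum [EGN] treated classes of rates of order $N^{-\theta}$. Landim, Mangi and Salvador [LMS] treated general rates of order $1/N$, for which there can be several stationary profiles. Theorem 2 shows that this multiplicity never occurs at a fixed positive boundary speed, however small.

Birmpa, Gonçalves and Tsagkarogiannis proved correlation bounds for the model of [DPTV] in [BGT1], and derived its fluctuations from product initial states in [BGT2]. They ask about stationary fluctuations, other boundary speeds and other mechanisms. We answer these questions for boundaries that run at the speed of the bulk. We do not treat $N$-dependent rates, and we give no formula for $\rho(\mathcal B)$.

### 1.3 Method

The bulk gives the window a memory whose influence decays like $t^{-1/2}$. This is the borderline decay in the uniqueness theory of chains with long memory [JÖP].

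Our main estimate, Proposition 6, says that the window can extract only $O(1/x)$ information from site $x$, hence a bounded amount from each dyadic scale. To prove it we observe the configuration through a noisy erasure channel whose strength varies slowly in space.

Suppose then that there are two stationary phases. We show that a bubble of one survives a quadrupling of its lifetime with probability at least $1/2$. Long bubbles therefore occupy a positive fraction of time, which contradicts the ergodicity of the other phase.

Several ideas come from elsewhere. The channel combines the local entropy method of Holley and Stroock [HS], the slow deformation of Mermin and Wagner, and the "less noisy" ordering of channels (see [MP]). The bubble argument is modeled on the Thouless effect [AN]. We also use Liggett's coupling [L] and a martingale decomposition in the style of Lu and Yau [LY].

Constants $c,C$ depend only on the mechanisms unless stated otherwise. For probability measures, $\|\nu-\nu'\|=\sup_G|\nu(G)-\nu'(G)|$.

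## 2. Preliminaries

We use the stirring construction, with a rate-one clock on each edge. The chain on the window and the sites $1,\dots,n$ is irreducible, and the next edge is silent for a unit time with probability $e^{-1}$. Hence
$$\inf_\eta P_\eta(\eta_1\in U)>0\quad\text{for every nonempty open }U.\tag{2.1}$$
If $\mu$ is invariant, $x\mapsto\mu(\eta(x))$ is bounded and affine, hence constant. We call this constant the *density* of $\mu$. It lies in $(0,1)$ by (2.1).

**Lemma 3.** (a) Suppose two processes use the same clocks for the window and for the edges in $[0,n]$, and initially agree there. Allow any further updates of the sites $x\ge n$. The processes agree on the window and on $[0,n/2]$ up to time $T$, except with probability at most $C(1+T)e^{-cn^2/(T+n)}$.

(b) For continuous $f$, $\|P_{t+u}f-P_tf\|_\infty\to0$ as $t\to\infty$, uniformly for bounded $u$.

*Proof.* (a) A disagreement must be carried by a stirring trajectory from $n$ to $n/2$. The mean number of trajectories leaving $n$ to the left is $T$, and each is a simple random walk.

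(b) (Compare [M].) We may take $f$ local. By (a), we may cut the system at $n=\lceil t^{2/3}\rceil$. The finite system is a discrete-time chain run by a Poisson clock of rate $b\asymp n$. The distance between the Poisson laws with means $bt$ and $b(t+u)$ is at most $Cu\sqrt{b/t}$, which tends to $0$. ∎

For an extremal invariant $\mu$, the stationary process is ergodic, and $T^{-1}\int_0^TP_tf\,dt\to\mu(f)$ in $L^2(\mu)$. By Lemma 3(b), the same holds for averages over integer times.

**Lemma 4.** Let $z_t(x)\in\{0,1\}$ evolve by stirring on $x\ge1$. At each ring of the edge $(0,1)$, let site $1$ receive the value $z_{t-}(0)$, where $z_t(0)$ is adapted and right-continuous with left limits. For $\phi\in\ell^1$, let $\phi_u$ be its discrete heat flow on $x\geq1$ with $\phi_u(0)=0$. Then
$$\langle\phi,z_t\rangle=\langle\phi_t,z_0\rangle+\int_0^t\phi_u(1)z_{t-u}(0)\,du+M,\qquad EM^2\le\tfrac12\|\phi\|_2^2.$$
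The same holds on a segment, with one boundary term for each end.

*Proof.* Apply Dynkin's formula to $\langle\phi_{t-u},z_u\rangle$. The bracket of the martingale is at most $\int_0^\infty\sum_x(\phi_u(x+1)-\phi_u(x))^2du=\frac12\|\phi\|_2^2$. ∎

A *sample* at time $t$ is a variable $O\in\{-1,2\}$ with $P(O=2\mid\text{path})=(1+\eta_t(0))/3$. Its conditional mean is $\eta_t(0)$. Different samples are conditionally independent given the path.

The *record* $(O_i)_{i\ge1}$ consists of samples at independent uniform times in the intervals $(i-1,i]$. For a reference density $\rho$, define $X_t$ as in Theorem 1 and put
$$S_n=\sum_{i\le n}(O_i-\rho),\qquad w_s(\eta)=s^{-1}E_\eta|S_s|.$$
Then $0\le w_s\le2$, and $w_s$ is continuous by Lemma 3(a). Also
$$E[S_n\mid\text{path}]=X_n,\qquad\|S_n-X_n\|_2\le2\sqrt n.\tag{2.2}$$
If $\mu$ is extremal with density $\rho$, then $\mu(w_s)\to0$ as $s\to\infty$.

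## 3. A monotone information functional

### 3.1 Conditioning cannot freeze the window

Let $\Lambda$ consist of the window and site $1$. The generator $\mathcal A=\mathcal B+\mathcal L_0$ is irreducible on the states of $\Lambda$. The point of the next lemma is that its bound is polynomial in $\ell$.

**Lemma 5.** Let $\psi>0$ depend on finitely many $\eta(x)$, $x\ge2$. Suppose that flipping one site changes $\log\psi$ by at most $\ell$, where $\ell\ge1$. For every $\xi$ and every state $a$ of $\Lambda$,
$$E_\xi[\psi(\eta_1);\ \eta_1|_\Lambda=a]\ge c\,\ell^{-C}E_\xi\psi(\eta_1).$$

*Proof.* Realize $\mathcal A$ by a clock numbered $0$ that applies i.i.d. random maps. For $k\ge1$, let clock $k$ exchange the sites $k$ and $k+1$. Let $Q$ be the law of the clocks and maps on $[0,1]$, tilted by $\psi=\psi(\eta_1)$. Let $N_k$ count the rings of clock $k$, and put $n_k=E_QN_k$ and $s_k=\sum_{j\le k}n_j$. Since $\psi$ is bounded above and below, $s_k=O(k)$.

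*Step 1: counting rings.* Let $\psi'$ be the value of $\psi$ when clocks $0,\dots,k$ are ignored, and let $Q'$ be the tilt by $\psi'$. We have $|\log(\psi/\psi')|\le\ell(k+N_k)$. Requiring these clocks to be silent gives $E\psi\ge e^{-k-C}E\psi'$. So the relative entropy satisfies $H(Q|Q')\le\ell(k+n_k)+k+C$.

Under $Q'$, $\sum_{j\le k}N_j$ is Poisson with mean at most $k+C$. The entropy inequality gives $s_k\le b(k+s_k-s_{k-1})$ for $k\ge1$, with $b=C\ell$. Thus $s_{k-1}\le k+(1-1/b)s_k$. Iterating and using $s_k=O(k)$,
$$s_k\le b(k+b).\tag{3.1}$$

*Step 2: finding a silent edge.* Let $m=\lceil B\ell^3\rceil$, with $B$ a large constant. By (3.1), $n_1\le C\ell^2$, and some $k\in(m,2m]$ has $n_k\le C\ell$.

Define $\psi''$ and $Q''$ by ignoring only clock $k$. The number of resulting discrepancies in $[2,\infty)$ is at most $2N_k+N_1$. Hence $H(Q|Q'')\le\ell(2n_k+n_1)+1\le C\ell^3$.

The value $\psi''$ depends on clocks $0,\dots,k-1$ only through the order and the marks of their rings. Let $N_*$ count these rings, and let $Z$ count those in $I=[1-\tau,1]$. Under $Q''$, given $N_*$, the variable $Z$ is binomial with parameters $(N_*,\tau)$. So $E_{Q''}e^{Z-2\tau N_*}\le1$, and
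$$E_QZ\le2\tau s_{2m}+C\ell^3\le m/4$$
if $B$ is large and $\tau=c/\ell$. With $Q$-probability at least $3/4$ we have $Z<m$, and then one of the clocks $1,\dots,m$ is silent in $I$.

*Step 3: freeing the window.* Let $j\ge1$ be the first clock that is silent in $I$. Condition on $j$, on the order and marks of the rings of clocks $0,\dots,j-1$ in $I$, and on all other rings. This determines $\psi$, so the times of the former rings are uniform order statistics in $I$. With $\tau'=\tau/(2m)$, it follows that clock $1$ is silent in $[1-\tau',1]$ with $Q$-probability at least $3/8$.

On that event, $\psi$ does not depend on clock $0$ during $[1-\tau',1]$. So $\Lambda$ evolves freely for time $\tau'\geq c\ell^{-4}$. By irreducibility it ends in $a$ with probability at least $c(\tau')^C$. ∎

### 3.2 The channel

Write $\sigma_x=2\eta(x)-1$. An observation $\zeta$ of $\eta$ consists of the exact state of the window and conditionally independent variables $\zeta_x\in\{0,\pm1\}$, $x\ge1$, with
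$$P(\zeta_x=\pm1\mid\eta)=p_x(1\pm r_x\sigma_x)/2.$$
We call $x$ *erased* if $\zeta_x=0$. The parameters are
$$r_x=(1-\delta)\big(1+(x/R)^{1/(4n)}\big)^{-n},\qquad p_x=r_x^2e^{-x/L},\qquad q_x:=p_xr_x^2\le\frac Rxe^{-x/L}.\tag{3.2}$$
Denote this channel by $\Pi_L$. Almost surely only finitely many sites are unerased.

Let $Y\in\{0,1\}$ be jointly distributed with $\eta_0$, the pair being independent of the clocks. Fix deterministic sampling times, with at most two in each interval $(t-1,t]$. Let $L(t)=\sqrt{A(T_*-t)}$.

The *data* at time $t$ are the samples taken so far and an observation $\zeta$ of $\eta_t$ through $\Pi_{L(t)}$. Earlier observations $\zeta$ are not retained. Let $\mathcal R$ consist of the samples and $(\zeta_x)_{x\ge2}$. Define
$$g=E[Y\mid\text{data}],\qquad V(t)=Eg^2,\qquad h_x=E\operatorname{Var}(g\mid\text{all data except }\zeta_x),$$
$$v=E\operatorname{Var}\big(E[Y\mid\eta_t|_\Lambda,\mathcal R]\bigm|\mathcal R\big).$$
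Note that $h_1\le E\operatorname{Var}(g\mid\mathcal R)\le v$.

**Proposition 6.** There are constants $\delta,n,R,L_0,c>0$ and $A\ge1$, depending only on $\mathcal B$, with the following property. For $t\ge1$ with $L=L(t)\ge L_0$, the function $V$ is continuous, and away from the sampling times
$$\dot V\le-c\,\mathcal D,\qquad\mathcal D:=v+\frac1{L^2}\sum_{x\ge1}\frac Lx\,h_x.$$

We first explain how $\dot V$ decomposes. If $\pi$ is a positive measure and $\varsigma=g\pi$, then
$$\frac d{dt}\sum\varsigma^2/\pi=2\dot\varsigma(g)-\dot\pi(g^2).\tag{3.3}$$
This is linear in the generator. For a fixed set $U$ of unerased sites it is $O(1+|U|)$, because $0\le g\le1$. We may therefore differentiate under the sum over $U$. Moreover, $V$ is affine in $p_x$, and $p_x\partial_{p_x}V=h_x$. Hence
$$\dot V=\dot V_\Lambda+\sum_{x\ge1}\dot V_x-\sum_{x\ge1}\frac{Ax}{2L^3}h_x.\tag{3.4}$$
Here $\dot V_\Lambda$ and $\dot V_x$ are the derivatives obtained by running only $\mathcal A$, or only $\mathcal L_x$, from the current joint law. A new sample is a random function of the observed window, so it does not change $V$.

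### 3.3 One edge

**Lemma 7.** Let $x\geq1$, $y=x+1$ and $\gamma=\log(q_x/q_y)$. There are $c_\delta,C_\delta>0$, depending only on $\delta$, such that for every real $F$ with $\gamma+|F|\le c_\delta$,
$$\dot V_x\le F(h_x-h_y)+\tfrac12(F^2+\gamma^2)h_y+C_\delta(r_x+\gamma+|F|)(F^2+\gamma^2)(h_x+h_y).$$

The constant $1/2$ matters: it is what permits the decay $q_x\asymp1/x$.

*Proof.* Write $r=r_x$, $p=p_x$, $q=q_x$ and $\varepsilon=r+\gamma+|F|$. We use only that $p\le r^2$, that $r\le1-\delta$, and that $\log(p_x/p_y)$ and $\log(r_x/r_y)$ lie in $[0,\gamma]$. Constants in this proof depend only on $\delta$.

Condition on all data except $\zeta_x$ and $\zeta_y$. These data are not affected by $\mathcal L_x$. Subtract from $Y$ its conditional mean. Put
$$\mathsf v=\operatorname{Var}g,\qquad b_z=\operatorname{Var}E[g\mid\zeta_z],\qquad\mathsf h_x=\mathsf v-b_y,\qquad\mathsf h_y=\mathsf v-b_x.$$
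It suffices to prove the inequality for $\dot{\mathsf v}$, $\mathsf h_x$ and $\mathsf h_y$.

Erasure at $x$ is independent of $\zeta_y$. So the correlation between a function of $\zeta_x$ and a function of $\zeta_y$ is at most $\sqrt p\le r$. This gives $b_x+b_y\le(1+r)\mathsf v$, and hence
$$\mathsf v\le C(\mathsf h_x+\mathsf h_y),\qquad b_y\le\mathsf h_y+r\mathsf v.\tag{3.5}$$

For $z\in\{x,y\}$ let $m_z=E\sigma_z$ and $d_z=E[Y\sigma_z]$. Put
$$d=|d_x|+|d_y|,\qquad\Delta=d_y-d_x,\qquad\tau=d_ym_x-d_xm_y,\qquad\mathsf e=(\Delta^2+r^2\tau^2)^{1/2}.$$
Since $\tau=m_z\Delta-d_z(m_y-m_x)$ for both values of $z$,
$$r\,d\,|m_y-m_x|\le4\mathsf e.\tag{3.6}$$
Splitting according to the erasures,
$$\mathsf v=p_x(1-p_y)a_x+p_y(1-p_x)a_y+p_xp_ya_{xy},\qquad a_z=\frac{r_z^2d_z^2}{1-r_z^2m_z^2},$$
where $a_{xy}$ is the variance of $g$ when neither site is erased. We have $b_z=p_za_z$, so $qd^2\le C\mathsf v$.

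*Step 1: one site unerased.* Under $\mathcal L_x$ we have $\dot d_x=-\dot d_y=\Delta$ and $\dot m_x=-\dot m_y=m_y-m_x$. Let
$$\varphi_z=\frac{2d_z\Delta}{1-r^2m_z^2}+\frac{2r^2m_zd_z^2(m_y-m_x)}{(1-r^2m_z^2)^2}.$$
By (3.6), $\varphi_z=2d_z\Delta+O(rd\mathsf e)$. Also $\dot a_x=r_x^2\varphi_x$ and $\dot a_y=-r_y^2(\varphi_y+O(\gamma rd\mathsf e))$.

Put $u_z^\pm=1\pm rm_z$. Differentiating $d_z^2/(1-r^2m_z^2)=\frac12\sum_\pm d_z^2/u_z^\pm$ gives
$$\varphi_y-\varphi_x=\sum_\pm\frac{u_x^\pm+u_y^\pm}2\Big(\frac{d_y}{u_y^\pm}-\frac{d_x}{u_x^\pm}\Big)^2
=\sum_\pm\frac{u_x^\pm+u_y^\pm}{2(u_x^\pm u_y^\pm)^2}(\Delta\pm r\tau)^2\ge\frac{2\mathsf e^2}{(1+r)^3}.$$
Since $q_y=qe^{-\gamma}$ and $p_x-p_y=O(\gamma r^2)$, we obtain
$$p_x(1-p_y)\dot a_x+p_y(1-p_x)\dot a_y\le-\frac{2(1-p)}{(1+r)^3}q\mathsf e^2+2\gamma qd_y\Delta+C\varepsilon\gamma qd\mathsf e.\tag{3.7}$$

*Step 2: both sites unerased.* Now $(\zeta_x,\zeta_y)\in\{\pm1\}^2$. Its law is bounded below and is within $O(r)$ of uniform. Write $g=g_0+g_1\zeta_x+g_2\zeta_y+g_3\zeta_x\zeta_y$, and put
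$$G=\max|g|,\quad H=d+G,\quad\omega=r_x/r_y,\quad Z=\omega\zeta_y-\zeta_x,\quad U=g_1-g_2/\omega.$$
Let $\alpha=E\zeta_x$, $\beta=E\zeta_y$, $\bar Z=EZ=r(m_y-m_x)$ and $k=1-\omega E[\zeta_x\zeta_y]$. Then $1-r^2\le k\le2$.

On expectations, the exchange acts by $\zeta_x\mapsto Z$, $\zeta_y\mapsto-Z/\omega$ and $\zeta_x\zeta_y\mapsto0$. Thus $g\mapsto UZ$ and $g^2\mapsto2g_0UZ+2g_3(g_2-g_1/\omega)Z$. Formula (3.3) becomes
$$\tfrac12\dot a_{xy}=-kU^2+(\omega-\omega^{-1})\big[U(g_2+g_3\alpha)-g_2g_3\bar Z/\omega\big].\tag{3.8}$$
Expanding $r\Delta=E[gZ]$ gives
$$r\Delta=(g_0-g_3)\bar Z-kU+(\omega-\omega^{-1})g_2+(\omega-1)(\alpha+\beta)g_3.\tag{3.9}$$
Since $g_2=E[g\zeta_y]+O(rG)$ and $E[g\zeta_y]=r_yd_y$, we have $|g_2|\le CrH$.

The values of $g$ at $(+,-)$ and $(-,+)$ are $g_0-g_3\pm(g_1-g_2)$. Its other two values are determined from these by $Eg=0$ and $E[g(\zeta_x+\zeta_y)]=r_xd_x+r_yd_y$. Hence
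$$G\le C\big(|g_0-g_3|+|U|+\gamma rH+rd\big).$$
With (3.9) and (3.6), this gives $G|\bar Z|\le C(r\mathsf e+|U|+\gamma rH)$. Substituting in (3.8),
$$\dot a_{xy}\le-cU^2+C\gamma rH\big(|U|+r\mathsf e+\gamma rH\big)\le C\gamma r^2H(\mathsf e+\gamma H).$$
Now $pG\le C\sqrt{\mathsf v}$ and $prd=\sqrt{pq}\,d\le Cr\sqrt{\mathsf v}$. So $prH\le Cr\sqrt{\mathsf v}$, and
$$p_xp_y\dot a_{xy}\le Cr\gamma\sqrt{\mathsf v}\big(\sqrt q\,\mathsf e+\gamma\sqrt{\mathsf v}\big).\tag{3.10}$$

*Step 3: completing the square.* By (3.6),
$$\mathsf h_y-\mathsf h_x=b_y-b_x=q\big[2d_y\Delta-\Delta^2-\gamma d_y^2+O(\varepsilon d(\mathsf e+\gamma d))\big].$$
Put $\phi=\gamma+|F|$ and $a=2(1-p)(1+r)^{-3}-|F|$. If $c_\delta$ is small, then $a>0$ and $1/a\le\frac12+C\varepsilon$. By (3.7) and (3.10),
$$\dot{\mathsf v}+F(\mathsf h_y-\mathsf h_x)\le-aq\mathsf e^2+\big(2|\gamma+F|\sqrt q|d_y|+C\varepsilon\phi\sqrt{\mathsf v}\big)\sqrt q\,\mathsf e-F\gamma qd_y^2+C\varepsilon\phi^2\mathsf v.$$
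Maximizing over $\mathsf e$ bounds the right side by $\frac12(F^2+\gamma^2)qd_y^2+C\varepsilon\phi^2\mathsf v$. Finally use $qd_y^2\le e^\gamma b_y$ and (3.5). ∎

### 3.4 Proof of Proposition 6

We choose $\delta$, then $n$, then $R$, then $A$ and $L_0$. We take $R$ and $L_0$ so large that $1-r_1\le2\delta$ and $1-p_1\le5\delta$.

*The boundary term.* Condition on $\eta_{t-1}$ and apply Lemma 5 to $\psi=\prod_{x\ge2}(1+r_x\zeta_x\sigma_x)$, with $\ell=\log(2/\delta)$. The samples in $(t-1,t]$ change conditional probabilities by a factor of at most $4$. So the conditional law $\pi$ of $\eta_t|_\Lambda$ given $\mathcal R$ satisfies
$$\min\pi\ge1/K,\qquad K=C\log^C(2/\delta).\tag{3.11}$$

Given $\mathcal R$, let $G$ be the centered version of $E[Y\mid\eta_t|_\Lambda,\mathcal R]$, and let $\mathsf v=\pi(G^2)$. If site $1$ were observed exactly, (3.3) would equal
$$-\sum_{a,a'}\pi(a)\mathcal A(a,a')(G(a')-G(a))^2\le-c\mathsf v/K,$$
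by irreducibility.

All denominators in (3.3) are at least $1/K$, and $\|G\pi\|_1\le\sqrt{\mathsf v}$. So noise of size $O(\delta)$ at site $1$ changes this derivative by at most $C\delta K^3\mathsf v$. Erasure of site $1$ has probability $O(\delta)$ and contributes at most $C\delta K^2\mathsf v$. Since $\delta K^4\to0$ as $\delta\to0$, we can fix $\delta$ so that
$$\dot V_\Lambda\le-c_0v,\tag{3.12}$$
with $c_0>0$ independent of $n$, $R$ and $L$.

*The bulk terms.* For real $z\ge1$ put
$$\kappa=\frac1{4n},\qquad\Gamma(z)=\frac{(z/R)^\kappa}{1+(z/R)^\kappa},\qquad f(z)=\frac{\Gamma(z)}z.$$
We have $-f'=\Gamma\,(1-\kappa(1-\Gamma))/z^2$, and the numerator is increasing. Hence, with $\Gamma=\Gamma(z)$,
$$f(z)-f(z+1)\ge\frac\Gamma{z^2}\Big(1-\kappa(1-\Gamma)-\frac1{z+1}\Big),\qquad\gamma_z:=\log\frac{q_z}{q_{z+1}}\le f(z)+\frac1L.$$
Apply Lemma 7 to the edge $(z,z+1)$ with $F_z=f(z)-3/L$. This is allowed when $R$ and $L_0$ are large, because $f\le R^{-\kappa}$. Note that $\frac12(F_z^2+\gamma_z^2)\le f^2-2f/L+5/L^2$, where $f=f(z)$.

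For $x=z+1\ge2$, the resulting coefficient of $h_x$ in (3.4) is at most
$$-\frac\Gamma{z^2}\Big[(1-\kappa)(1-\Gamma)-\frac1{z+1}-C_\delta\Gamma(r_z+f)\Big]-\frac{2f}L+\frac{C_\delta f^2}L+\frac{C_\delta}{L^2}-\frac{Ax}{2L^3}.$$
We have the three bounds
$$\Gamma r_z\le\Gamma(1-\Gamma)^n\le\frac{1-\Gamma}n,\qquad f\le R^{-\kappa}(1-\Gamma),\qquad\frac1{z+1}\le\big(\tfrac12+R^{-\kappa}\big)(1-\Gamma).$$
So the bracket is nonnegative and $C_\delta f\le1$, once $n$ and then $R$ are large. Since $f\ge\Gamma(1)/x$, the coefficient is at most
$$-\frac1{L^2}\Big(\Gamma(1)\frac Lx-C_\delta+\frac A2\frac xL\Big)\le-\frac{\Gamma(1)}{2L^2}\frac Lx$$
for large $A$.

The coefficient of $h_1$ is at most $C_\delta(R^{-\kappa}+1/L)$, which is at most $c_0/2$ for large $R$ and $L_0$. Since $h_1\le v$, this term is absorbed by (3.12). ∎

From now on $\delta,n,R,A$ are fixed.

## 4. A coupling with few discrepancies at every scale

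Couple two copies $(\eta,\xi)$ as follows. The generators $\mathcal B$ act independently. Each edge has an active clock and a passive clock, both of rate one. The copy $\eta$ exchanges at active rings. The copy $\xi$ does the same, unless $\eta-\xi$ has opposite nonzero values at the two ends of the edge. In that case it exchanges at passive rings instead.

Let $\chi_x=|\eta(x)-\xi(x)|$. Away from the window, discrepancies follow the active stirring, and adjacent opposite discrepancies annihilate at rate $2$.

For a law $\nu$ and an invariant law $\mu$, start the coupling from $\nu\otimes\mu$. Let $\lambda_T$ be its law at a uniform time in $[0,T]$. The marginals of $\lambda_T$ are $\nu_T=T^{-1}\int_0^T\nu P_t\,dt$ and $\mu$.

**Lemma 8.** (a) Fix $\rho$, $s$ and $\theta>0$. There is $x_0$ such that, for all large $T$ and all $\nu,\mu$,
$$\lambda_T(\chi_{x_0})\le\nu_T(w_s)+\mu(w_s)+\theta.$$

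(b) If $\nu$ and $\mu$ are extremal invariant measures with the same density, then $\lambda_T(\chi_x)\to0$ as $x,T\to\infty$.

*Proof.* Let $\eta^\ell_x$ be the average of $\eta$ over $[x,x+\ell)$. We first show that for fixed $\ell$, uniformly in the initial law,
$$\lambda_T(\chi_x)-\lambda_T|\eta_x^\ell-\xi_x^\ell|\to0\qquad(x,T\to\infty).\tag{4.1}$$

Let $\lambda$ be a limit point of $\lambda_T$ seen from $x$. It is invariant for the coupled exclusion process on $\mathbb Z$. Let $o_{y,z}$ be the indicator of opposite discrepancies at $y$ and $z$. Stationarity of $\chi_y$ gives
$$\lambda(\chi_{y+1}+\chi_{y-1}-2\chi_y)=2\lambda(o_{y-1,y}+o_{y,y+1}).$$
A bounded convex sequence on $\mathbb Z$ is constant, so $\lambda(o_{y,y+1})=0$.

Suppose $\lambda(o_{y,y+j})=0$ for all $y$ and all $j\le k$. The rate of entering $\{o_{y,y+k}=1\}$ then vanishes, and it is at least $\lambda(o_{y,y+k+1})$. By induction, $\eta-\xi$ has a single sign $\lambda$-almost surely. This proves (4.1).

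Next let $\pi$ be any invariant measure. Letting $t\to\infty$ in Lemma 4, for the stationary process,
$$\eta^\ell_x-\rho=\int_0^\infty k(u)\big(\eta_{-u}(0)-\rho\big)\,du+M,\qquad EM^2\le1/\ell.$$
Here $k$ is the density of the hitting time of $0$ by a walk started uniformly in the block. It is a mixture of rate-$2$ gamma densities of shape at least $x$, so $\|k(\cdot+h)-k\|_1\le C|h|/\sqrt x$. We may therefore average $\eta_{-u}(0)$ over a time interval of length $s$, at a cost of $Cs/\sqrt x$. By (2.2),
$$\pi|\eta^\ell_x-\rho|\le\pi(w_s)+\ell^{-1/2}+Cs/\sqrt x.\tag{4.2}$$
All limit points of $\nu_T$ are invariant. By compactness, for fixed $x$ and $\ell$, (4.2) holds for $\nu_T$ up to an error $o(1)$ uniform in $\nu$.

For (a), combine (4.1) and (4.2), choosing $\ell$, then $x_0$, then $T$. For (b), let $x,T\to\infty$ and then $\ell,s\to\infty$. ∎

Let $\varepsilon_0>0$ be a constant depending only on $\mathcal B$, chosen in Section 5. Call a pair $(\eta,\xi)$ *good* if
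$$\sum_{\ell\le y<2\ell}\chi_y\le\varepsilon_0\ell\quad\text{for every power of two }\ell\in[\ell_0,\theta\sqrt T].$$

**Lemma 9.** For $x_0\ge1$, $\ell_0\ge2x_0$ and $\theta\in(0,1)$,
$$\lambda_T(\text{not good})\le C\big(\lambda_T(\chi_{x_0})+\ell_0^{-1}+\theta\big).$$

*Proof.* Let $z$ be the process of Lemma 4 driven by the active clocks to the right of $x_0$, with $z_0\equiv1$ on $y\ge1$ and $z_t(0)=\chi_{x_0}(t)$. Then $\chi_{x_0+y}(t)\le z_t(y)$. With $\phi(y)=\ell^{-1}e^{-y/\ell}$, the average of $\chi$ over $[\ell,2\ell)$ is at most $e^2\langle\phi,z_t\rangle$.

Put $a=\varepsilon_0/(3e^2)$. It suffices that each of the three terms in Lemma 4 be at most $a$ for every relevant $\ell$.

The initial term is at most $C\ell/\sqrt t$. It exceeds $a$ only if $t\le C\theta^2T$.

The martingale term has variance at most $1/\ell$. By a union bound over powers of two, it exceeds $a$ for some $\ell$ with probability at most $C/\ell_0$.

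For the boundary term, put $b=e^{-1/\ell}$. The sine transform gives
$$\phi_u(1)=\frac2{\pi\ell}\int_0^\pi e^{-2u(1-\cos k)}\frac{b\sin^2k}{1-2b\cos k+b^2}\,dk.$$
This decreases in $u$, and its integral is $\sum_y\phi(y)\le1$. So for all $\ell$ at once, the boundary term is at most $\sup_{0<u\le t}u^{-1}\int_{t-u}^t\chi_{x_0}(u')\,du'$. By the Hardy–Littlewood maximal inequality, this exceeds $a$ with probability at most $\lambda_T(\chi_{x_0})/a$ when $t$ is uniform in $[0,T]$. ∎

## 5. Comparing boundary records

For a law $\mathsf M$ of the observation, let $\mathcal E_x(\mathsf M,g)=\inf_\varphi\mathsf M(g-\varphi)^2$, the infimum being over functions $\varphi$ that do not depend on $\zeta_x$. This is the mean conditional variance of $g$ given the other coordinates. It is monotone and concave in $\mathsf M$.

Let $\Pi_\eta$ be the product law of $(\zeta_x)_{x\ge1}$ given $\eta$.

**Lemma 10.** There is a constant $C_1$ with the following property. For a pair $(\eta,\xi)$, put $\mathsf M=(\Pi_\eta+\Pi_\xi)/2$ and $\mathcal K(x)=C_1\sum_{y\ge x}q_y\chi_y$. For every bounded $g$ and every $m\geq0$,
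$$\Pi_\eta g-\Pi_\xi g\le\Big((e^{\mathcal K(m+1)}-1)\,\Pi_\xi g^2\Big)^{1/2}+C\Big(\sum_{x\le m}e^{\mathcal K(x)}\mathcal E_x(\mathsf M,g)\Big)^{1/2}.$$

*Proof.* Work under $\mathsf M$, with the hidden configuration equal to $\eta$ or $\xi$. Let $W_x=E\operatorname{Var}(g\mid\zeta_{>x})$, so that $W_0=0$.

Condition on $\zeta_{>x}$ and let $\bar g=E[g\mid\zeta_{\ne x}]$. Given $\sigma_x$, the variable $\zeta_x$ is independent of $\bar g$. So
$$\operatorname{Var}E[\bar g\mid\zeta_x]=\frac{q_x\operatorname{Cov}(\bar g,\sigma_x)^2}{1-r_x^2(E\sigma_x)^2}\le q_x\chi_x\operatorname{Var}g.$$
Write $g=\bar g+(g-\bar g)$ and average over $\zeta_{>x}$. This gives
$$W_x-W_{x-1}\le(1+\delta)q_x\chi_xW_x+(1+\delta^{-1})\mathcal E_x.$$
Since $(1+\delta)q_x\le1-\delta^2$, we get $W_x\le e^{C_1q_x\chi_x}(W_{x-1}+C\mathcal E_x)$. Therefore
$$e^{\mathcal K(m+1)}W_m\le C\sum_{x\le m}e^{\mathcal K(x)}\mathcal E_x.$$

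Let $\hat g=E[g\mid\zeta_{>m}]$. Under either product law, $g-\hat g$ has $L^2$ norm at most $\sqrt{2W_m}$. The $\chi^2$-divergence between the two laws at site $y$ is at most $Cq_y\chi_y$. Enlarging $C_1$ if needed, Cauchy–Schwarz gives
$$\Pi_\eta\hat g-\Pi_\xi\hat g\le\big((e^{\mathcal K(m+1)}-1)\Pi_\xi\hat g^2\big)^{1/2}.$$
Replacing $\hat g$ by $g$ on both sides costs at most $C(e^{\mathcal K(m+1)}W_m)^{1/2}$. ∎

We now fix $\varepsilon_0$ by $C_1R\varepsilon_0=\frac12\log2$.

**Proposition 11.** There is $C_*$, depending only on $\mathcal B$, with the following property. For all $x_0,M\ge1$ and $\theta\in(0,1)$ there is $D$ such that the statements below hold for all $T\ge D$, all $\nu$ and all invariant $\mu$. Let $\mathbf P$ and $\mathbf Q$ be the laws of $(O_i)_{i\le MT}$ for the processes started from $\nu_T$ and from $\mu$. Put $\mathfrak e=C_*(\lambda_T(\chi_{x_0})+\theta)$.

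(i) For every event $G$, $\mathbf P(G)\le\mathfrak e+D\,\mathbf Q(G)$.

(ii) For some $L\ge\sqrt T$,
$$\|\mathbf P-\mathbf Q\|^2+\|\nu_T\Pi_L-\mu\Pi_L\|^2\le\mathfrak e+D\Big(T^{-1/2}\sum_{x\geq1}e^{-x/(D\sqrt T)}\lambda_{2T}(\chi_x)\Big)^{1/2}.$$

It is essential that $C_*$ does not depend on $M$.

*Proof.* Fix $\ell_0\ge\max(2x_0,1/\theta)$. Constants $C'$ may depend on $x_0,M,\theta$, but not on the parameters $\alpha,\varepsilon\in(0,1/2]$ used below.

*A time of small dissipation.* Let $P(Y=1)=\alpha$. Start the process from $\nu_T$ if $Y=1$ and from $\mu$ if $Y=0$. Apply Proposition 6 with $T_*=(M+2)T$ and no samples. Since $V\le\alpha$, there is $t_*\in[1,\theta T]$ with
$$L^2\mathcal D(t_*)\le C'\alpha,\qquad\sqrt T\le L:=L(t_*)\le C'\sqrt T.$$
Let $\lambda$ be $\lambda_T$ evolved for time $t_*$, and let $\nu'$ be its first marginal. Then $\|\lambda-\lambda_T\|\le\theta$ and $\lambda\le2\lambda_{2T}$. By Lemma 9,
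$$\beta:=\lambda(\text{not good})\le C(\lambda_T(\chi_{x_0})+\theta).$$

*Removing the window.* Write $\Pi=\Pi_L$, $g=P(Y=1\mid\zeta)$ and $\mathbb M=(\nu'\Pi+\mu\Pi)/2$. Then $\mathbb M$ is at most $1/\alpha$ times the law of $\zeta$. Let $\tilde g$ be $g$ with the window coordinate set to a fixed state.

By (3.11), the conditional law of the window given $\zeta_{\ge1}$ is bounded below under $\mathbb M$. Hence
$$\mathbb M(g-\tilde g)^2\le\frac{Cv}\alpha\le\frac{C'}T,\qquad\sum_x\frac Lx\mathcal E_x(\mathbb M,\tilde g)\le\frac C\alpha\sum_x\frac Lxh_x\le C'.\tag{5.1}$$

*Good pairs.* By (3.2), each dyadic block contributes at most $C_1R$ to $\mathcal K$. For a good pair, each block with $\ell\in[\ell_0,\theta\sqrt T]$ contributes at most $\frac12\log2$. All other blocks together contribute at most $C'$. So
$$e^{\mathcal K(x)}\le C'(L/x)^{1/2}\qquad(1\le x\le L).$$
Take $m=\lfloor\varepsilon L\rfloor$. Then $e^{\mathcal K(m+1)}\le C'\varepsilon^{-1/2}$, and $e^{\mathcal K(x)}\le C'\varepsilon^{1/2}L/x$ for $x\le m$.

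Integrate Lemma 10 for $\tilde g$ over good pairs. By concavity of $\mathcal E_x$ and (5.1),
$$\nu'\Pi(g)-\mu\Pi(g)\le\beta+\Big(\lambda\big(e^{\mathcal K(m+1)}-1;\text{good}\big)\,\mu\Pi(\tilde g^2)\Big)^{1/2}+C'\varepsilon^{1/4}+C'T^{-1/2}.\tag{5.2}$$

*Adding the record.* Take the record from time $t_*$ on. Its law is $\mathbf Q$ if $Y=0$. If $Y=1$, its law $\mathbf P'$ satisfies $\|\mathbf P'-\mathbf P\|\le\theta$. Conditioning on the sampling times and applying Proposition 6,
$$E\big[P(Y=1\mid\text{record})^2\big]\le V(t_*).\tag{5.3}$$

*Proof of (i).* We have $V(t_*)=E[Yg]=\alpha\,\nu'\Pi(g)$ and $\mu\Pi(g)\le2\alpha$. So (5.2) gives
$$V(t_*)/\alpha\le\beta+2\alpha+C'\varepsilon^{-1/4}(\alpha+T^{-1/2})^{1/2}+C'\varepsilon^{1/4}+C'T^{-1/2}.$$
Choose $\varepsilon$ small, then $\alpha$ small, then $T$ large. The right side is then at most $\beta+\theta$. The left side of (5.3) is at least
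$$\frac{\alpha^2\mathbf P'(G)^2}{\alpha\mathbf P'(G)+\mathbf Q(G)}\ge\alpha\mathbf P'(G)-\mathbf Q(G).$$
This proves (i).

*Proof of (ii).* Take $\alpha=1/2$. The left side of (5.2) equals $4\operatorname{Var}g$. The total variation distance between two hypotheses with equal priors is twice the mean distance of the posterior from $1/2$. So $4\operatorname{Var}g$ bounds $\|\nu'\Pi-\mu\Pi\|^2$, and by (5.3) it also bounds $\|\mathbf P'-\mathbf Q\|^2$.

Choose $\varepsilon$ with $C'\varepsilon^{1/4}\le\theta$. For good pairs,
$$e^{\mathcal K(m+1)}-1\le C'\varepsilon^{-1/2}\mathcal K(m+1)\le C'\varepsilon^{-3/2}L^{-1}\sum_xe^{-x/L}\chi_x.$$
Insert this in (5.2) and use $\lambda\le2\lambda_{2T}$. ∎

## 6. Proof of Theorem 1

### 6.1 All extremal measures have the same density

Suppose $\mu$ and $\mu'$ are extremal invariant measures with densities $\rho\ne\rho'$. Center the record at $\rho$. Choose $\varepsilon>0$ with $3\varepsilon<|\rho-\rho'|$ and $3C_*\varepsilon<1/5$. Choose $s$ so that $w=w_s$ satisfies $\mu(w)<\varepsilon/8$. Fix an integer $J\ge32/\varepsilon$. Put
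$$u_T=\frac1T\int_0^TP_tw\,dt,\qquad\mathcal S_T=\{u_T\le\varepsilon\}.$$

**Claim.** For all large integers $T$, the process started from any $\eta\in\mathcal S_T$ hits $\mathcal S_{4T}$ by time $4JT$ with probability at least $1/2$.

*Proof.* Take $\nu=\delta_\eta$. Lemma 8(a) gives a fixed $x_0$ with $\lambda_T(\chi_{x_0})\le2\varepsilon$ for all large $T$. Proposition 11(i), with $M=4J$ and $\theta=\varepsilon$, gives $\mathbf P(G)\le1/5+D\mathbf Q(G)$. Define
$$Z_j=\frac1{4T}\sum_{i=4T(j-1)}^{4Tj-s}\frac{|S_{i+s}-S_i|}s,\qquad G_j=\{Z_1,\dots,Z_j\le\varepsilon/8\},$$
with $G_0$ the whole space. By ergodicity at integer times, $Z_j\to\mu(w)$ in $\mathbf Q$-probability. So $\mathbf P(G_J)\ge3/4$ for large $T$.

There is $j<J$ with $\mathbf P(G_j\setminus G_{j+1})\le1/J$. By Lemma 3(b), $E_\xi Z_1=u_{4T}(\xi)+o(1)$ uniformly in $\xi$. For the process started from $\nu_T$, the Markov property gives
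$$E[u_{4T}(\eta_{4Tj});G_j]\le E[Z_{j+1};G_j]+o(1)\le\frac\varepsilon8+\frac2J+o(1)\le\frac\varepsilon4.$$
So $\eta_{4Tj}\in\mathcal S_{4T}$ with probability at least $3/4-1/4$. Starting from $\nu_T$ amounts to starting from $\eta$ and waiting a uniform time in $[0,T]$. ∎

Fix a large integer $T_0$ and let $T_k=4^kT_0$. Let $H_k$ be the supremum over initial states of the mean hitting time of $\mathcal S_{T_k}$.

Since $u_{T_0}$ is continuous and $\mu(u_{T_0})<\varepsilon$, the set $\mathcal S_{T_0}$ has nonempty interior. So $H_0<\infty$ by (2.1). The claim and repeated trials give
$$H_{k+1}\le2(H_k+4JT_k).$$
Since $T_{k+1}=4T_k$, it follows that $H_k\le BT_k$ for some $B$ independent of $k$.

Now start from $\mu'$ and let $T=T_k$. The set $\mathcal S_T$ is hit by time $2BT$ with probability at least $1/2$. We have $|P_tu_T-u_T|\le2t/T$. So at any time $t\le\varepsilon T/2$ after the hit, $u_T\le3\varepsilon$ with conditional probability at least $1/3$. Computing the mean time spent in $\{u_T\le3\varepsilon\}$ before time $(2B+1)T$, we obtain
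$$\mu'(u_{T_k}\le3\varepsilon)\ge\frac\varepsilon{12(2B+1)}\quad\text{for all }k.$$
But $u_T\to\mu'(w)$ in $L^2(\mu')$, and $\mu'(w)\ge|\rho'-\rho|>3\varepsilon$. This is a contradiction.

### 6.2 Uniqueness and convergence

Let $\nu$ and $\mu$ be extremal. They have the same density. Lemma 8(b) and Proposition 11(ii) give $\|\nu\Pi_L-\mu\Pi_L\|\to0$ along a sequence $L\to\infty$.

For fixed $m$, the probability of no erasure in $[1,m]$ stays bounded below. On that event the channel on these sites is an invertible matrix that does not depend on $L$. So $\nu$ and $\mu$ have the same finite-dimensional marginals, and $\nu=\mu$.

By the Krein–Milman theorem the invariant measure is unique. By Lemma 3(b), every limit point of $\delta_{\eta^n}P_{t_n}$ with $t_n\to\infty$ is invariant. This proves Theorem 1(a).

We record two consequences. Fix $M$, and let $\mathbf P^\eta$ be the law $\mathbf P$ of Proposition 11 for $\nu=\delta_\eta$. As $T\to\infty$,
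$$\mathbf Q(G_T)\to0\quad\Longrightarrow\quad\sup_\eta\mathbf P^\eta(G_T)\to0,\tag{6.1}$$
$$\int\|\mathbf P^\eta-\mathbf Q\|\,\mu(d\eta)\to0.\tag{6.2}$$
For (6.1), note that $\nu_T(w_s)\to\mu(w_s)$ uniformly in $\nu$. So Lemma 8(a) makes $\mathfrak e$ arbitrarily small in Proposition 11(i). For (6.2), integrate Proposition 11(ii) over $\eta$. Then use Jensen's inequality and Lemma 8(b) with $\nu=\mu$.

### 6.3 The occupation time

Let $\mathfrak s(T)=\sup_\eta\sup_{t\le T}E_\eta|X_t|$. This function is continuous, nondecreasing and at most $T$.

Suppose $|X|$ reaches $8\mathfrak s(T)$ before time $T$. By the strong Markov property, $|X_T|\ge4\mathfrak s(T)$ then has conditional probability at least $3/4$. Its unconditional probability is at most $1/4$. So that level is reached with probability at most $1/3$. Iterating gives $P_\eta(\sup_{t\le T}|X_t|\ge8k\mathfrak s(T))\le3^{-k}$, and hence
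$$\big\|\sup_{t\le T}|X_t|\big\|_2\le C\mathfrak s(T)\quad\text{for every initial law.}\tag{6.3}$$

It remains to show that $\mathfrak s(T)=O(T^a)$ for every $a\in(1/2,1)$. Suppose not. Choose record times $T_n\to\infty$ of $\mathfrak s(T)/T^a$, and put $s_n=\mathfrak s(T_n)$. Then, for large $n$,
$$s_n\ge T_n^a,\qquad\mathfrak s(\beta T_n)\le\beta^as_n\quad(0<\beta\le1).\tag{6.4}$$
In particular there are states $\eta^n$ with $E_{\eta^n}|X_{T_n}|\ge s_n/2$. By (2.2) and (6.3), $X_t/s_n$ and $S_{\lfloor t\rfloor}/s_n$ are bounded in $L^2$ for $t\le T_n$, and their difference tends to zero in $L^2$.

*From the stationary state.* Fix an integer $k$. Put $b=T_n/k$ and $\phi_n(\eta)=E_\eta X_b$. By (6.4), waiting first for a uniform time in $[0,\beta T_n]$ changes this mean by at most $2\beta^as_n$. Since $E_\mu X_b=0$,
$$|\phi_n(\eta)|\le2\beta^as_n+Cs_n\|\mathbf P^\eta-\mathbf Q\|^{1/2}+o(s_n),$$
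where the records are those with $T=\beta T_n$ and $M=1/\beta$. By (6.2), and since $\beta$ is arbitrary, $\mu|\phi_n|=o(s_n)$.

Split $X_{T_n}$ into $k$ blocks and subtract their conditional means. The resulting martingale differences are orthogonal, so
$$E_\mu|X_{T_n}|\le C\sqrt k\,\mathfrak s(T_n/k)+k\,\mu|\phi_n|\le Ck^{1/2-a}s_n+o(s_n).$$
Since $k$ is arbitrary, $X_{T_n}/s_n\to0$ in probability under $\mu$.

*From $\eta^n$.* Wait a uniform time in $[0,\beta T_n]$. By (6.1), $S_{\lfloor T_n\rfloor}/s_n$ then tends to zero in probability, and hence in $L^1$. Removing the wait gives
$$E_{\eta^n}|X_{T_n}|\le2\beta^as_n+o(s_n).$$
For small $\beta$ this contradicts the choice of $\eta^n$. Theorem 1 is proved. ∎

## 7. Proof of Theorem 2

Let $X^-_t=\int_0^t(\eta_u(0)-\rho_-)\,du$ and $X^+_t=\int_0^t(\eta_u(N)-\rho_+)\,du$.

By Lemma 3(a), each end of the segment agrees with its half-line process up to time $N^{2-\varepsilon}$, outside an event of superpolynomially small probability. Split longer times into intervals of this length and apply Theorem 1(b) to each. After renaming $\varepsilon$, we get for every initial law and every $T\ge0$
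$$\big\|\sup_{t\le T}|X^\pm_t|\big\|_2\le C_\varepsilon N^\varepsilon\big(\sqrt T+T/N\big).\tag{7.1}$$

**Part (a).** Start from $\mu_N$, divide (7.1) by $T$ and let $T\to\infty$. The mean occupations at $0$ and $N$ are $\rho_-$ and $\rho_+$, up to $O(N^{-1+\varepsilon})$. The mean profile is exactly affine, and the current is minus its slope.

**Part (b).** Let $\lambda_k=4N^2\sin^2(k\pi/2N)$, so that $4k^2\le\lambda_k\le\pi^2k^2$ for $k<N$. Dynkin's formula gives
$$\mathcal Y^N_t(k)=e^{-\lambda_kt}\mathcal Y^N_0(k)+\int_0^te^{-\lambda_k(t-u)}\big(dB_k(u)+dM_k(u)\big),\tag{7.2}$$
where
$$B_k(t)=N^{-1/2}\big(e_k(1/N)X^-_{tN^2}+e_k(1-1/N)X^+_{tN^2}\big).$$
By (7.1),
$$\big\|\sup_{u\le t}|B_k(u)|\big\|_2\le CkN^{-1/2+\varepsilon}(\sqrt t+t).\tag{7.3}$$
The $M_k$ are martingales with jumps $O(kN^{-3/2})$ and brackets
$$\langle M_k,M_l\rangle_t=\int_0^t\frac1N\sum_{x=0}^{N-1}\nabla_Ne_k(x)\nabla_Ne_l(x)\big(\eta_{uN^2}(x)-\eta_{uN^2}(x+1)\big)^2du,\tag{7.4}$$
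where $\nabla_Ne(x)=N(e((x+1)/N)-e(x/N))$.

Integrating by parts, the supremum over $t\le T$ of the integral in (7.2) has second moment at most $C_Tk^2$. Divide (7.2) by $\sqrt N$. Each Fourier coefficient of the empirical density then converges to that of $\rho_t$, which proves (b).

**Part (c).** The hypothesis implies that of (b). We identify the limit of (7.4).

Average the law of the configuration over macroscopic time and over spatial shifts. Every limit point is invariant for symmetric exclusion on $\mathbb Z$. It is therefore a mixture of Bernoulli product measures [L, Chapter VIII.1]. So in (7.4) we may replace $(\eta(x)-\eta(x+1))^2$ by $2\eta^\ell_x(1-\eta^\ell_x)$. The $L^1$ error vanishes as $N\to\infty$ and then $\ell\to\infty$.

It remains to show that for $t>0$, $a\in(0,1)$ and $x=\lfloor aN\rfloor$,
$$\limsup_NE\big|\eta^\ell_x(tN^2)-\rho_t(a)\big|\le\ell^{-1/2}.\tag{7.5}$$
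Apply Lemma 4 on the segment to the block average, and subtract the affine profile $\bar\rho$. The martingale contributes at most $\ell^{-1/2}$. The initial term converges in probability to $\rho_t(a)-\bar\rho(a)$, by its Fourier expansion.

The left boundary term is $\int_0^{tN^2}\kappa(u)(\eta_{tN^2-u}(0)-\rho_-)\,du$. Here $\kappa$ is the average over $y$ in the block of the hitting densities
$$\frac2N\sum_{j<N}\sin\frac{j\pi y}N\,\sin\frac{j\pi}N\,e^{-\lambda_ju/N^2}.$$
So $|\kappa(u)|\le C/u$ and $|\kappa'(u)|\le C/u^2$. The range $u\le N$ contributes $o(1)$, since a walk is unlikely to travel distance $aN$ in time $N$. On the range $u\ge N$, integration by parts and (7.1) give $O(N^{-1/2+\varepsilon})$ in $L^2$. The right boundary term is treated in the same way. This proves (7.5).

Thus the brackets (7.4) converge in probability to those of the $W_k$. Apply the martingale central limit theorem [EK, Theorem 7.1.4], conditionally on $\eta_0$. Any finite family of the $M_k$ converges to the corresponding $W_k$, independently of $\mathcal Y_0$.

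By (7.2) and (7.3), any finite family of modes converges. The bound $C_Tk^2$, the summability of $k^{-4}k^2$ and the tightness of $\mathcal Y^N_0$ control the remaining modes uniformly on $[0,T]$. This proves (c).

**Part (d).** In the stationary process, (7.2) gives $\mathcal Y^N_0(k)=\int_{-\infty}^0e^{\lambda_ku}(dB_k+dM_k)$. The martingale part has variance at most $Ck^2/\lambda_k\le C$. By (7.3), the other part has $L^2$ norm at most
$$CkN^{-1/2+\varepsilon}\int_0^\infty\lambda_ke^{-\lambda_ku}(\sqrt u+u)\,du\le CN^{-1/2+\varepsilon}.$$
So $\mathcal Y^N_0$ is tight in $\mathcal H$.

By (c), every limit point is invariant for the limiting Ornstein–Uhlenbeck process with $\rho_t=\bar\rho$. Letting $t\to\infty$ in that process shows that the limit point is centered Gaussian.

To compute the covariance, let $f$ be a finite combination of the $e_k$, with Dirichlet heat flow $f_t$. Let $m=\bar\rho(1-\bar\rho)$. We have $\frac d{dt}\int mf_t^2=-2\int m(f_t')^2+\int m''f_t^2$ and $m''=-2(\rho_+-\rho_-)^2$. So the variance of the field tested against $f$ is
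$$\int_0^\infty\!\!\int_0^12m(f_t')^2\,da\,dt=\int_0^1mf^2\,da-(\rho_+-\rho_-)^2\big\langle f,(-\partial_a^2)^{-1}f\big\rangle.$$
The Dirichlet Green function is $(a\wedge b)(1-a\vee b)$, which gives (d). ∎

## References

[AN] M. Aizenman, C. M. Newman, Discontinuity of the percolation density in one-dimensional $1/|x-y|^2$ percolation models, *Comm. Math. Phys.* 107 (1986).

[BGT1] P. Birmpa, P. Gonçalves, D. Tsagkarogiannis, Space-time bounds for the stirring process with births and deaths, arXiv:2512.12902.

[BGT2] P. Birmpa, P. Gonçalves, D. Tsagkarogiannis, Non-equilibrium density fluctuations for the stirring process with weak boundary dynamics, arXiv:2610.32701.

[DPTV] A. De Masi, E. Presutti, D. Tsagkarogiannis, M. E. Vares, Current reservoirs in the simple exclusion process, *J. Stat. Phys.* 144 (2011).

[E] C. Erignoux, Hydrodynamic limit of boundary driven exclusion processes with nonreversible boundary dynamics, arXiv:1712.04877.

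[EGN] C. Erignoux, P. Gonçalves, G. Nahum, Hydrodynamics for SSEP with non-reversible slow boundary dynamics, Parts I and II, arXiv:1912.09841 and arXiv:1912.09842.

[EK] S. N. Ethier, T. G. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.

[ELX] C. Erignoux, C. Landim, T. Xu, Stationary states of boundary driven exclusion processes with nonreversible boundary dynamics, arXiv:1711.06201.

[HS] R. Holley, D. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, *Comm. Math. Phys.* 55 (1977).

[JÖP] A. Johansson, A. Öberg, M. Pollicott, Unique Bernoulli $g$-measures, *J. Eur. Math. Soc.* 14 (2012).

[L] T. M. Liggett, *Interacting Particle Systems*, Springer, 1985.

[LMO] C. Landim, A. Milanés, S. Olla, Stationary and nonequilibrium fluctuations in boundary driven exclusion processes, *Markov Process. Related Fields* 14 (2008).

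[LMS] C. Landim, J. Mangi, B. Salvador, Exclusion processes with non-reversible boundary: hydrodynamics and large deviations, *J. Stat. Phys.* 192 (2025), 157.

[LY] S. L. Lu, H.-T. Yau, Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics, *Comm. Math. Phys.* 156 (1993).

[M] T. Mountford, A coupling of infinite particle systems, *J. Math. Kyoto Univ.* 35 (1995).

[MP] A. Makur, Y. Polyanskiy, Comparison of channels: criteria for domination by a symmetric channel, *IEEE Trans. Inform. Theory* 64 (2018).

[S] H. Spohn, Long range correlations for stochastic lattice gases in a non-equilibrium steady state, *J. Phys. A* 16 (1983).
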